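# The Picard group of the Severi variety is finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every degree and genus, the conjecture of Diaz and Harris on divisor classes of Severi varieties of plane curves. A Lefschetz theorem for the locus where the geometric genus drops reduces the problem to curves with an ordinary quadruple point.

## 1. Introduction

Fix $d\ge2$ and $0\le g\le\binom{d-1}2$, and put $\delta=\binom{d-1}2-g$. Let $V=V_{d,g}\subset\mathbb P^N$ be the variety of irreducible complex plane curves of degree $d$ with $\delta$ nodes and no other singularities. It is smooth, and it is irreducible by Harris [H]. Let $W$ be the normalization of its closure.

Diaz and Harris [DH1, DH2] showed that the divisorial part of $W\setminus V$ consists of four loci whose general curves are reduced: $CU$ (a cusp), $TN$ (a tacnode), $TR$ (a triple point) and $\Delta$ (one more node). Away from codimension two, $W$ carries a family $\pi$ of nodal curves of arithmetic genus $g$ mapping to $\mathbb P^2$. With $H$ the class of a line, put
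$$A=\pi_*(H^2),\qquad B=\pi_*(H\cdot\omega_\pi),\qquad C=\pi_*(\omega_\pi^2).$$
Let $TL$ be the divisor of curves tangent to a fixed line, and $NL$ that of curves with a node on it. By [DH1], $TR$ is a rational combination of $A,B,C,\Delta$, and
$$CU=3A+3B+C-\Delta,\qquad TL=A+B,\qquad NL=(d-1)A-\tfrac12TL.\tag{1}$$

Diaz and Harris conjectured that, up to torsion, every divisor is a combination of $A,B,C$ and the components of $\Delta$. Vakil [V, §3] recalls this conjecture and uses these classes to count curves with prescribed codimension one behaviour.

**Theorem.** *For all $d\ge 2$ and all $g$:*

*(a) $\operatorname{Cl}(W)\otimes\mathbb Q$ is spanned by $A,B,C$ and the components of $\Delta$.*

*(b) $\operatorname{Pic}(V)$ is finite.*

*(c) A smooth projective model of $V$ has no nonzero holomorphic $1$-forms or $2$-forms.*

**Previous results.** To my knowledge the conjecture was known only near the two ends of the range of $g$. It holds for very few nodes (see Miret–Xambó [MX] for one node), and for genus small compared with the degree (Edidin [E]). The analogous conjecture for Hurwitz spaces was recently proved by Wen [W], building on Deopurkar–Patel, Mullane and Landesman–Levy. Through [DP] it applies to Severi varieties on Hirzebruch surfaces $\mathbb F_m$ with $m$ large, but it does not settle the plane case.

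**Method.** Fixing the points at infinity turns the Severi variety into an affine cone. We show that its low degree intersection cohomology injects into the cohomology of its resolved boundary, even after subsets of codimension four are discarded (§§2–3). Iterating down to unions of lines shows that a class is determined by its germs at ordinary quadruple points (§§4–5). We then match these germs with known divisors (§6).

Induction through the boundary follows Arbarello–Cornalba [AC]. Forcing degeneration by coalescing branch points is an idea of Diaz [D]. Degeneration to lines goes back to Severi and [H].

**Conventions.** Cohomology has rational coefficients. For $S$ normal of dimension $n$, put $I_S=IC_S[-n]$, so that $\mathcal H^0(I_S)=\mathbb Q$ and $IH^i(S)=H^i(S,I_S)$. We use the decomposition theorem and the formalism of weights [BBD, S], including the following standard facts.

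* **(I1)** For a resolution $\pi:Y\to S$, the map $\mathbb Q_S\to R\pi_*\mathbb Q_Y$ factors through a split injection $I_S\to R\pi_*\mathbb Q_Y$.
* **(I2)** Restriction to the complement of a closed subset of codimension $c$ is injective on $IH^i$ for $i\le c$, and bijective for $i<c$. With (I1), this gives every Weil divisor a class in $IH^2(S)\subset H^2(S_{\rm sm})$.
* **(I3)** Suppose $\mathbb G_m$ contracts an affine variety to a point. The cohomology of a complex that is locally constant along orbits equals its stalk at that point, so taking cohomology preserves upper bounds on weights. In particular $IH^i$ is pure of weight $i$.

We also use simultaneous normalization of families with constant $\delta$-invariant over a normal base [CL].

## 2. Severi cones

Fix a line $L$ and write $\mathbb P^2\setminus L=\mathbb C^2$. Let $\Omega\subset\mathbb P^N$ consist of the curves meeting $L$ in $d$ distinct points. All these curves are reduced. Intersection with $L$ maps $\Omega$ onto the complement $\mathcal B$ of the discriminant in $\mathbb P^d$.

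The fibre $\mathbb A_a$ over $a\in\mathcal B$ is the affine space of polynomials $F(x,y)$ with a fixed top degree part. It has dimension $\binom{d+1}2$. Scaling $\mathbb C^2$ contracts it to a single curve, the union of $d$ lines through the origin.

Let $\mathcal X=\mathcal X_{d,g}$ be the preimage of $\Omega$ in $W$, with fibres $X_a$. The total $\delta$-invariant $\delta(\Gamma)$ of a curve $\Gamma$ is upper semicontinuous. It is at most $\binom d2$, with equality exactly for unions of lines.

**Lemma 1.** *Let $\Gamma$ be a general member of an irreducible subvariety $\Sigma\subset\mathbb A_a$. Then $\operatorname{codim}\Sigma\ge\delta(\Gamma)$. If $k$ branches at one singular point of $\Gamma$ have total multiplicity $m$, then*
$$\operatorname{codim}\Sigma\ge\delta(\Gamma)+2m-k-2.$$

*Proof.* Near $\Gamma$ the family is equisingular and can be normalized simultaneously. A tangent vector $\dot F$ has degree less than $d$, so it is determined by the form
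$$\eta=\dot F\,dx/F_y=\dot x\,dy-\dot y\,dx$$
on the normalization $\tilde\Gamma$. This form is regular at finite points and has at most double poles at infinity. Riemann–Roch gives $h^0(K_{\tilde\Gamma}+2H)=\binom{d+1}2-\delta(\Gamma)$, which proves the first bound.

Let the branches have centres $p_i\in\tilde\Gamma$ and multiplicities $m_i$. Tangent vectors that do not move the singular point form a subspace of codimension at most two. For these vectors, $\eta$ vanishes to order at least $2m_i-1$ at $p_i$. By Bézout's theorem, $2H-\sum(2m_i-1)p_i$ has positive degree on every component of $\tilde\Gamma$. Hence these $2m-k$ conditions on $H^0(K+2H)$ are independent. ∎

The same count shows that the nodes of a nodal curve can be smoothed independently within $\mathbb A_a$. A point of $\mathcal X$ over a nodal curve is therefore a choice of $\delta$ *persistent* nodes whose normalization leaves the curve connected. It is a smooth point of $X_a$. We call the other nodes *smoothed*.

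**Definition.** A *Severi cone* is an irreducible normal $\mathbb G_m$-variety $S$ with a finite equivariant map $s\mapsto\Gamma_s$ to $\mathbb A_a$, such that the codimension of the image equals the $\delta$-invariant $\delta_S$ of its general curve. Its *boundary* is
$$\partial S=\{s:\delta(\Gamma_s)>\delta_S\}.$$

The coordinate ring of $S$ is a nonnegatively graded domain with degree zero part $\mathbb C$. So $S$ contracts to a unique *vertex*. The vertex lies in $\partial S$ unless $\delta_S=\binom d2$.

The next lemma says that few equations suffice to force the genus to drop.

**Lemma 2.** *Let $\Sigma\subset\partial S$ be irreducible and closed, of codimension $c$ in $S$, and let $z\in\Sigma$ be general. There are an analytic neighbourhood $U$ of $z$ in $S$, an integer $r\ge1$, and a subset $Z\subset U\times\mathbb C$ defined by $r+1$ holomorphic equations, such that:*

* *$r=1$ or $r\le c-3$;*
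* *the projection $\mu:Z\to U$ is finite, has image in $\partial S$, and is bijective over $\Sigma\cap U$.*

*Proof.* Choose general linear coordinates, small bidiscs around the singular points of $\Gamma_z$, and a small connected $U$. By normality, $U\setminus\partial S$ is connected. Over it, the normalizations of the parts of $\Gamma_s$ inside the bidiscs form a smooth family of bordered surfaces. Their boundary circles correspond to the branches of $\Gamma_z$.

Comparing Euler characteristics gives
$$\delta(\Gamma_z)-\delta_S=\sum(h+k-1).$$
The sum is over the connected components of these surfaces, where $h$ is the genus and $k$ is the number of boundary circles.

Choose a component $R_s$ that is not a disc. Let its branches have multiplicities $m_1,\dots,m_k$, with sum $m$. Lemma 1 gives
$$c\ge(h+k-1)+(2m-k-2)=h+2m-3.\tag{2}$$

The function $x$ makes $R_s$ a cover of a disc, of degree $m\ge2$. Its monic branch polynomial $\beta_s(t)$ has degree $m+2h+k-2\ge m$. The coefficients are bounded, so they extend holomorphically to $U$. The roots of $\beta_s$ are roots of the local discriminant of $\Gamma_s$. Since $\Sigma$ is equisingular near $z$, the polynomial $\beta_s$ has just one distinct root for $s\in\Sigma$.

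*Case $h\ge2$.* Take $r=m-1$ and
$$Z=\{(s,t):\beta_s(t)=\beta_s'(t)=\dots=\beta_s^{(m-1)}(t)=0\}.$$
A smooth cover of degree $m$ has ramification at most $m-1$ over any point, so $\mu(Z)\subset\partial S$. If $m=2$, then $r=1$. If $m\ge3$, then (2) gives $c-r\ge h+m-2\ge3$.

*Case $h\le1$.* It suffices to find a holomorphic function $\varphi$ on $U$ that vanishes on $\Sigma$ and has no zeros outside $\partial S$. We then take $r=1$ and $Z=\{\varphi=t=0\}$.

Glue in $k$ discs to extend $R_s$ to a cover $\hat R_s\to\mathbb P^1$, branched additionally only at infinity, with poles $p_i$ of orders $m_i$. Suppose all roots of $\beta_s$ lie within $\epsilon$ of a point $x_0$. Then $w_i=(x-x_0)^{-1/m_i}$ identifies disjoint neighbourhoods of the $p_i$ with discs of radii $\varrho_i=\epsilon^{-1/m_i}$. The covector $dw_i(p_i)$ is independent of $x_0$, up to an $m_i$-th root of unity.

If $h=0$, then $k\ge2$. Choose a coordinate $\zeta$ on $\hat R_s$ with its zero at $p_1$ and its pole at $p_2$. Put
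$$\kappa=\frac{d\zeta}{dw_1}(p_1)\cdot\frac{d(1/\zeta)}{dw_2}(p_2),\qquad \varphi=\kappa^{m_1m_2}.$$
Koebe's quarter theorem and the disjointness of the discs give $0<|\kappa|\le16/(\varrho_1\varrho_2)$.

If $h=1$, let $\Lambda$ be the period lattice of the holomorphic form that equals $dw_1$ at $p_1$. By Koebe's theorem, all nonzero periods have modulus at least $\varrho_1/4$. Put $\varphi=(g_2(\Lambda)^3-27g_3(\Lambda)^2)^{m_1}$.

In both cases $\varphi$ is holomorphic and nowhere zero on $U\setminus\partial S$, and it is bounded by a constant times a positive power of $\epsilon$. So it extends to $U$ and vanishes on $\Sigma$. ∎

**Grafting.** We will use the following construction repeatedly. Let $G$ be a simple graph on $\{1,\dots,d\}$ with $g-h+d-m$ edges. Assume that no edge lies inside $\{1,\dots,m\}$, and that every component of $G$ meets this set. Take lines $\ell_1,\dots,\ell_d$ with distinct directions, the first $m$ passing through the origin, with no other triple points.

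To a curve of $V_{m,h}$ near $\ell_1\cup\dots\cup\ell_m$, add the remaining lines. Declare the new node near $\ell_i\cap\ell_j$ to be smoothed exactly when $ij\in G$. This gives a point of $\mathcal X_{d,g}$. By normality and finiteness, the construction extends to a holomorphic map $\iota$ into $\mathcal X_{d,g}$, defined near the points of $\mathcal X_{m,h}$ over $\ell_1\cup\dots\cup\ell_m$.

**Corollary 3.** *(i) The boundary of a Severi cone $S$ has pure codimension one. Its normalized components are Severi cones with invariant $\delta_S+1$.*

*(ii) The image of $S$ contains all unions of lines in $\mathbb A_a$. In particular its general curve is nodal.*

*(iii) Every fibre $X_a$ is irreducible of dimension $2d+g-1$.*

*Proof.* Apply Lemma 2 to a component $\Sigma$ of $\partial S$. Locally $\mu(Z)\subset\Sigma$, so $c\le r$, which forces $c=1$. Lemma 1 now gives (i). Iterating (i) gives (ii), because the unions of lines form an affine space $\mathbb A^d$.

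By Lemma 1, each normalized component of $X_a$ is a Severi cone with invariant $\delta$. By (ii) it contains a point over a nodal union of lines. Such points correspond to connected graphs $G$ on $\{1,\dots,d\}$ with $d-1+g$ edges, the edges being the smoothed nodes.

If $ij,jk\in G$ and $ik\notin G$, call the replacement of $ij$ by $ik$ a *slide*. A fibre of $\mathcal X_{3,0}$ is an affine bundle over the position of the singular point, so it is smooth and irreducible. Grafting it shows that a slide does not change the component of $X_a$.

By slides we can make the vertex $d$ adjacent to all the others. Suppose then that $i,j,k<d$, that $ij\in G$, and that $ik\notin G$. The slides $id\mapsto ik$ and $ij\mapsto id$ together replace $ij$ by $ik$. These replacements connect all graphs on $\{1,\dots,d-1\}$ with $g$ edges. This proves (iii). ∎

For general $a$, the fibre $X_a$ is normal, hence a Severi cone, and $I_{\mathcal X}|_{X_a}=I_{X_a}$.

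## 3. A Lefschetz theorem for the boundary

Let $S$ be a Severi cone of dimension $n$ with $\partial S\ne\emptyset$. Choose a projective resolution $\pi:Y\to S$ such that $D=\pi^{-1}(\partial S)$ is a simple normal crossings divisor. Let $\tilde D$ be the disjoint union of its components, with map $\rho:\tilde D\to\partial S$.

**Proposition 4.** *Let $\Theta\subset\partial S$ be closed, of dimension at most $n-4$. For $i\le2$, the map*
$$IH^i(S)\longrightarrow H^i(\rho^{-1}(\partial S\setminus\Theta))$$
*given by (I1) is injective.*

*Proof.* **Step 1: weights.** Put $P=I_S|_{\partial S}$ and $E=R\rho_*\mathbb Q$. The complex $P$ has weights $\le0$ and is a direct summand of $R\pi_*\mathbb Q_D$. The complex $E$ is pure of weight $0$, so it is a direct sum of shifted simple perverse sheaves.

The fibre of $\mathbb Q_D\to\mathbb Q_{\tilde D}$ has weights $\le-1$. Hence the map $P\to E$ embeds the weight $k$ quotient $G_k$ of ${}^p\mathcal H^k(P)$ as a direct summand of ${}^p\mathcal H^k(E)$.

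**Step 2: supports.** Let $Q$ be a simple summand of $G_k$, with support $\Sigma$. Take $c,r,U,\mu$ from Lemma 2. We claim that $k\ge n-r$.

The composite $P\to E\to Q[-k]$ is surjective on ${}^p\mathcal H^k$, and it factors through $P|_\Sigma$. Over $U$ it therefore factors through $\mu_*\mu^*P$, because $\mu$ is bijective over $\Sigma$.

The pullback of $I_S$ to $U\times\mathbb C$ lies in perverse degree $n+1$. Restriction to the zero set of one function maps ${}^pD^{\ge j}$ into ${}^pD^{\ge j-1}$, and finite pushforward is t-exact. Thus $\mu_*\mu^*P\in{}^pD^{\ge n-r}$, which proves the claim.

**Step 3: conclusion.** By (I3), $IH^i(S)=H^i(\partial S,P)$ is pure of weight $i$. Let $\xi$ be a nonzero element. Choose $k$ minimal such that $\xi$ lifts to some $\xi'\in H^i({}^p\tau_{\le k}P)$.

The kernel of ${}^p\mathcal H^k(P)\to G_k$ contributes only weights less than $i$ to $H^{i-k}$, again by (I3). By purity and the minimality of $k$, the image $\bar\xi\in H^{i-k}(G_k)$ of $\xi'$ is therefore nonzero.

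So $H^{i-k}(Q)\ne0$ for some simple summand $Q$ of $G_k$. This requires $k\le i+\dim\Sigma\le n-c+2$. Step 2 gives $r\ge c-2$. By Lemma 2 we must have $r=1$, and so $k\ge n-1$.

Now $i-k\le3-n<-\dim\Theta$. Since $G_k$ is perverse, $H^{i-k}_\Theta(G_k)=0$, so $\bar\xi$ stays nonzero on $\partial S\setminus\Theta$. By Step 1, the image of $\xi'$ in $H^i(\partial S\setminus\Theta,{}^p\tau_{\le k}E)$ is nonzero. Since ${}^p\tau_{\le k}E$ is a direct summand of $E$, the proposition follows. ∎

## 4. Reduction to mild singularities

For $\Gamma\in\Omega$, let $J\subset I^{es}\subset\mathcal A\subset\mathcal O_\Gamma$ be the Jacobian, equisingular and conductor ideals [DH2]. Put $\varepsilon(\Gamma)=\operatorname{length}(\mathcal A/I^{es})$.

By the standard formula for the colength of $I^{es}$ [GLS, §II.2], a singular point of multiplicity $m$ contributes
$$(m-2)+\sum_{p\text{ free}}(m_p-1)+\sum_{p\text{ satellite}}m_p$$
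to $\varepsilon(\Gamma)$. The sums run over the further points blown up in its minimal embedded resolution. It follows that if $\varepsilon(\Gamma)\le2$, then:

$(*)$ *Either all singularities of $\Gamma$ are simple (ADE), or they are nodes and one ordinary quadruple point.*

In both cases $\mathcal A/J$ then has length at most three.

**Lemma 5.** *An irreducible family in $\Omega$ with general member $\Gamma$ has codimension at least $\delta(\Gamma)+\min(\varepsilon(\Gamma),3)$. If $\varepsilon(\Gamma)\le2$, then $\Omega$ is versal for the singularities of $\Gamma$ simultaneously.*

*Proof.* Tangent vectors to an equisingular family lie in $H^0(I^{es}(d))$. So both statements follow once we show that $H^1(\mathcal K(d))=0$ for every ideal $J\subset\mathcal K\subset\mathcal A$ with $\operatorname{length}(\mathcal A/\mathcal K)\le3$.

Suppose this fails. Duality gives $0\ne\sigma\in H^0(\mathcal K^{-1}(-3))$, where $\mathcal K^{-1}=\mathcal Hom(\mathcal K,\mathcal O_\Gamma)$. This sheaf contains $\mathcal O_{\tilde\Gamma}$ with colength at most three, so $h^0(\mathcal K^{-1}(-1))\le3$. Multiplying $\sigma$ by quadratic forms, we see that its support imposes at most three conditions on conics. The support is therefore a line, say $y=0$.

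Write $F=yF_1$. Since $J\subset\mathcal K$, the section $\sigma F_y$ is regular on $\Gamma$. It vanishes on $F_1=0$, so locally it is a multiple of $F_1$. But $F_y=F_1$ on the line. Thus $\sigma$ is a regular section of $\mathcal O_{\mathbb P^1}(-3)$, a contradiction. ∎

Call $\Gamma$ *mild* if it satisfies $(*)$, if $\Omega$ is versal for it, and if its quadruple point, when there is one, has general cross-ratio. Here "general" excludes finitely many values, chosen so that Lemma 7 below applies to the tangent cone. Mildness is an open condition, and a superscript $\circ$ denotes the mild locus.

By Lemma 5, the non-mild curves with $\delta(\Gamma)\ge j$ have codimension at least $j+3$ in $\Omega$. The same bound holds in $\mathbb A_a$ for general $a$. For such $a$, the set $S\setminus S^\circ$ has codimension at least three in every Severi cone $S$. By (I2), $IH^i(S^\circ)=IH^i(S)$ for $i\le2$.

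**Proposition 6.** *For general $a$ and $i=1,2$, the natural map $H^i(X_a^\circ)\to IH^i(X_a)$ is zero.*

*Proof.* Let $\xi\in H^i(X_a^\circ)$. Consider the cones $S$ obtained from $X_a$ by repeatedly normalizing a boundary component. We show, by induction on dimension, that the pullback of $\xi$ vanishes in $IH^i(S)$.

Suppose $\delta_S=\binom d2$. A point of $S$ over a nodal union of lines is specified by successive choices of nodes. These nodes are labelled by pairs of points at infinity, so there is no monodromy. Hence the finite map $S\to\mathbb A^d$ is birational, and therefore an isomorphism. The claim is clear in this case.

Otherwise apply Proposition 4 with $\Theta=\partial S\setminus S^\circ$. Let $D'$ be a component of $\rho^{-1}(\partial S\setminus\Theta)$. It maps into some component of $\partial S$. By induction and (I1), $\xi$ vanishes on a resolution $Y'$ of the mild part of that component.

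Resolve a component of $D'\times_SY'$ that dominates $D'$. The result is projective and surjective over the smooth variety $D'$, so pullback to it is injective on cohomology. Thus $\xi$ vanishes on $D'$, as required. ∎

It remains to understand the difference between $IH^i$ and $H^i$ on the mild locus.

## 5. Quadruple points

Let $X$ be a general fibre of $\mathcal X_{m,h}$, and label its points at infinity $1,\dots,m$. Let $\Delta_0$ be the part of $\partial X$ whose general curves are irreducible. Let $\Delta_I$ be the part where a rational component splits off with points at infinity $I$. When $h=0$ we have $\Delta_I=\Delta_{I^c}$.

**Lemma 7.** *In the following cases $IH^1(X)=0$, and $IH^2(X)$ is as indicated.*

| $(m,h)$ | generators of $IH^2(X)$ | further information |
|---|---|---|
| $(4,0)$ | $TR\ne0$ | $\Delta_{ij}=TR$ and $\Delta_i=-TR$ |
| $(4,1)$ | $\Delta_0\ne0$ | $\Delta_i=-\Delta_0/12$ |
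| $(5,0)$ | the $\Delta_{ij}$ | |
| $(5,1)$ | $\Delta_0$ and the $\Delta_{ij}$ | |
| $(5,2)$ | $\Delta_0$, $TR$ and the $\Delta_i$ | |

*Proof.* Choose coordinates so that the points at infinity have finite slopes $a_i$. For $(T,p_i)\in\overline{\mathcal M}_{h,m}$, let $\mathcal V\subset\mathcal O_T(\sum p_i)^{\oplus2}$ consist of the pairs $(x,y)$ with $y-a_ix$ regular at $p_i$. Where $H^1(\mathcal V)=0$, the spaces $H^0(\mathcal V)$ form a vector bundle $\mathcal Y$. Its total dimension is $2m+h-1=\dim X$.

A point of $X\setminus\partial X$, or a general point of a boundary component, determines data $(T,p_i,x,y)$: normalize the persistent singularities and contract any line. This assignment is injective, since a contracted line is recovered from its point of attachment and its slope.

The dual of $H^1(\mathcal V)$ consists of the pairs $\omega_1,\omega_2\in H^0(\omega_T)$ such that $\omega_1+a_i\omega_2$ vanishes at $p_i$ for all $i$. On the curves just described, this space is zero for $h=0$. It is also zero for $h=1$, because the generator of $H^0(\omega_T)$ is nonzero at three or more of the $p_i$.

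For $h=2$ the curve $T$ is irreducible. A nonzero pair must be linearly independent, since no nonzero form has four zeros. The form $x\omega_1+y\omega_2$ has no poles, so it equals $u\omega_1+v\omega_2$ for constants $u,v$. Thus
$$(y-v)/(x-u)=-\omega_1/\omega_2$$
has degree two and takes the value $a_i$ at $p_i$. It follows that the quintic, including any contracted line, has a triple point at $(u,v)$. By Lemma 5, the only divisor along which this happens is $TR$.

By Zariski's main theorem, $X$ embeds as an open subset of $\mathcal Y$ after removing a set of codimension two, and also $TR$ when $h=2$. In particular $X$ is unirational. By (I2) and (I3), $IH^i(X)$ for $i\le2$ is a weight $i$ subspace of $H^i(X_{\rm sm})$, so it comes from a smooth projective model. Hence $IH^1(X)=0$, and $IH^2(X)$ is spanned by divisors.

The group $\operatorname{Pic}(\overline{\mathcal M}_{h,m})_{\mathbb Q}$ is generated by boundary classes for $h\le1$, and by these together with the $\psi_i$ for $h=2$ [AC]. The principal part of $x$ at $p_i$ is a section of $-\psi_i$ that vanishes exactly along $\Delta_i$. For $h\le1$ it is a nonzero linear form on the fibres of $\mathcal Y$ over smooth curves, so $\Delta_i=-\psi_i$.

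For $h=2$ the divisor $\Delta_i$ is irreducible, since it parametrizes pointed one-nodal quartics. The divisor $TR$ is also irreducible: quintics with a triple point and a second singular point form an affine bundle over the pairs of distinct points. This gives the last three rows.

On $\overline{\mathcal M}_{0,4}$, each $\psi_i$ is the class of a point. Moreover $TR$ is the fibre over $(a_1,\dots,a_4)$. Indeed, projection from a triple point identifies $(T,p_i)$ with $(\mathbb P^1,a_i)$. Conversely, if a coordinate $t$ takes the values $a_i$ at the $p_i$, then partial fractions give $y-v=t(x-u)$ for some constants $u,v$.

On irreducible curves of genus one, $\psi_i=\lambda=\delta_{\rm irr}/12$. This gives the relations in the first two rows.

Finally, for $m=4$ the variety $X$ is isomorphic in codimension one to $\mathcal Y$ when $h=0$, and to the part of $\mathcal Y$ over irreducible curves when $h=1$. So the two generators are nonzero. ∎

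Call a mild point $z\in\mathcal X$ *special of genus $h\in\{0,1\}$* if $\Gamma_z$ has a quadruple point near which the neighbouring curves of $V$ have connected normalization of genus $h$.

**Lemma 8.** *At a mild point that is not special, $I_{\mathcal X}=\mathbb Q$. At a special point of genus $h$, the stalk of $\mathcal H^i(I_{\mathcal X})$ is the group $IH^i(X)$ for $(m,h)=(4,h)$.*

*Proof.* By versality, the germ of $\mathcal X$ is, up to a smooth factor, a product over the singular points of the curve. Each factor is a normalized branch of the closure of a locus of nodal curves in a miniversal deformation space.

For a simple singularity, this space is the quotient of a Cartan algebra by its Weyl group, and each such branch is the finite image of a linear subspace. A normal germ that is the finite image of a smooth germ has $I=\mathbb Q$.

For an ordinary quadruple point, plane quartics form a versal deformation. The normalized branches are products of vertex germs of spaces $\mathcal X_{m_j,h_j}$ with $\sum m_j=4$. Factors with $m_j\le3$ involve only simple singularities. The space $\mathcal X_{4,3}$ is smooth, and so is the incidence variety $\mathcal X_{4,2}$. Only $\mathcal X_{4,0}$ and $\mathcal X_{4,1}$ remain, and (I3) identifies their stalks. ∎

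For $\xi\in IH^2(\mathcal X)$ and $z$ special, write the germ of $\xi$ at $z$ as $\nu_z(\xi)\,TR$ in genus $0$, and as $\nu_z(\xi)\,\Delta/8$ in genus $1$. The number $\nu_z(\xi)$ is locally constant along the special locus. By Lemma 7, the local branches of our divisors contribute as follows:
$$\begin{array}{ll}
h=0:& TR\mapsto1,\qquad \Delta_{ij}\mapsto1,\qquad\Delta_i\mapsto-1,\\
h=1:& \Delta_0\mapsto12,\qquad\Delta_i\mapsto-1.
\end{array}\tag{3}$$
In genus $1$ the divisor $TR$ is locally empty. Branches of $\Delta$ that come from smoothed nodes are Cartier and contribute $0$.

## 6. Matching the local invariants

A *piece* is a pair $\alpha=(e,p)$ with $e\ge1$, $p\ge0$ and $\delta(\alpha):=\binom{e-1}2-p\ge0$. Pieces are added coordinatewise, and
$$\delta(\alpha+\beta)=\delta(\alpha)+\delta(\beta)+e(\alpha)e(\beta)-1.\tag{4}$$
A piece may carry $k\ge1$ *legs*, written $\alpha^k$, provided that
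$$p\ge k-1,\qquad\delta(\alpha)\ge\binom{k-1}2.\tag{5}$$
An *$(m,h)$-type* is an unordered collection of pieces with sum $(d,g-h)$, carrying $m$ legs in total.

A special point of genus $h$ has a $(4,h)$-type. To define it, normalize the quadruple point and the persistent nodes. A connected component of degree $e$ and arithmetic genus $g'$, containing $k$ of the four branches, gives $(e,g'+k-1)^k$.

Condition (5) is exactly the condition for the existence of a connected simple graph with $e$ vertices, first Betti number $p-k+1$, and $k$ pairwise nonadjacent vertices. So every $(m,h)$-type gives a grafting map. In particular, every $(4,0)$-type and every $(4,1)$-type occurs.

**Lemma 9.** *The number $\nu_z(\xi)$ depends only on the type of $z$.*

*Proof.* By versality we can deform away the smoothed nodes while keeping the other singularities. The pieces then become irreducible curves.

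After blowing up the quadruple point, each piece varies in a Severi variety of irreducible curves on $\mathbb F_1$, of fixed class and genus. Every such variety is irreducible by Tyomkin [T]. The special points of a given type with no smoothed nodes therefore form an irreducible family. The claim follows from local constancy. ∎

To *fuse* two legs, replace them by a single leg, adding their pieces if these are distinct. For a type with five labelled legs, let $\nu_{ij}$ be the value of $\nu(\xi)$ on the type obtained by fusing $i$ and $j$.

**Lemma 10.** **(R0)** *For every $(5,0)$-type, $\nu_{12}+\nu_{34}=\nu_{13}+\nu_{24}$.*

*If $\nu(\xi)$ vanishes on all $(4,0)$-types, then also:*

**(R1)** *For every $(5,1)$-type, the ten numbers $\nu_{ij}$ are equal.*

**(R2)** *Given a $(5,2)$-type, choose three legs. Replace the pieces carrying them by their sum plus $(0,1)$, and replace these three legs by two. The ten resulting $(4,1)$-types have the same value.*

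*Proof.* Let $\iota$ be a grafting map for the given $(5,h)$-type, near a general vertex. Outside a subset of codimension three, it maps to mild non-special points, where $\xi$ is an ordinary cohomology class. By (I2) and (I3), we obtain a class $\iota^*\xi$ in the group $IH^2(X)$ of Lemma 7.

Grafting does not change the deformation of a quadruple point. So $\nu_s(\iota^*\xi)=\nu_{\iota(s)}(\xi)$ at special points $s$. We use the following special points, scaled to lie near the vertex:

* $s_{ij}$, for $h=0,1$: a conic with points at infinity $i,j$, and three lines through a point of the conic. It has genus $h$.
* $t_{ij}$, for $h=1,2$: a nodal cubic, and lines $i,j$ through its node. It has genus $h-1$.
* $u_i$, for $h=2$: a quartic with a triple point, and line $i$ through that point. It has genus $0$.

The type of $\iota(s_{ij})$ is obtained by fusing $i$ and $j$. For $h=2$, the types of the points $\iota(t_{ij})$ are those described in (R2). Now apply (3).

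For $h=0$, write $\iota^*\xi=\sum c_{ij}\Delta_{ij}$. Then $\nu_{12}=c_{34}+c_{35}+c_{45}-c_{12}$, and similarly for the other pairs. Both sides of (R0) equal $\sum_{i\le4}c_{i5}$.

For $h=1$, write $\iota^*\xi=c_0\Delta_0+\sum c_{ij}\Delta_{ij}$. The value at $t_{ij}$ is $c_{ij}$, so $c_{ij}=0$. The value at every $s_{ij}$ is then $12c_0$.

For $h=2$, write $\iota^*\xi=c_0\Delta_0+c\,TR+\sum c_i\Delta_i$. The value at $u_i$ is $c-c_i$, so $c_i=c$. The value at every $t_{ij}$ is then $10c_0-2c$. ∎

**Proposition 11.** *Let $g\ge4$. Every $\xi\in IH^2(\mathcal X)$ can be changed by a rational combination of $TR$ and components of $\Delta$ so that $\nu(\xi)$ vanishes on all types.*

*Proof.* For $\alpha+\beta=(d,g)$, let $\Delta_{\alpha,\beta}$ be the part of $\Delta$ where the curve has two components with these degrees and genera. At a special point, the local branch $\Delta_I$ parametrizes reducible curves exactly when no piece has legs both in $I$ and outside $I$. It then belongs to $\Delta_{\alpha,\beta}$, where $\alpha$ is the sum of the pieces with legs in $I$.

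There is at most one splitting $\alpha_0+\beta_0=(d,g)$ with $\delta(\alpha_0)=0$ and $p(\beta_0)=0$. When it exists, put $\Delta_*=\Delta_{\alpha_0,\beta_0}$.

Call a type *extendable* if some piece may carry one more leg. In a non-extendable type, every piece with one leg has $p=0$.

**Step 1: genus 0.** Use $TR$ to make $\nu$ vanish on the one-piece type, if there is one.

Among the types with at most two pieces, $\Delta_{\alpha,\beta}$ has value $\pm1$ on those with pieces $\alpha,\beta$, and value $0$ on the others. So we can also make $\nu$ vanish on all types $[\alpha^2\beta^2]$, and on all types $[\alpha^3\beta]$ with $p(\beta)=0$. These conditions involve distinct splittings.

Suppose $[\alpha^3\beta]$ has $p(\beta)\ge1$. Apply (R0) to $[\alpha^3\beta^2]$, with legs $123\,|\,45$:
$$\nu_{45}=\nu_{14}+\nu_{25}-\nu_{12}=0.$$
Thus $\nu$ vanishes on all types with at most two pieces.

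Next take an extendable type with at least three pieces, and add a leg. Label two legs of the enlarged piece $1,2$. Label legs on two other distinct pieces $3,4$. Then (R0) expresses the original value $\nu_{12}$ through types with fewer pieces. In particular, $\nu$ vanishes on extendable types with three pieces.

By (5), the only non-extendable types with at least three pieces are those of the form $[\alpha_0^2\beta\gamma]$. Apply (R0) to $[\alpha_0^2\beta_3\beta_4\beta_5]$, with legs $1,2$ on $\alpha_0$:
$$\nu_{34}+\nu_{15}=\nu_{45}+\nu_{13}.$$
By (4), $\nu_{15}$ and $\nu_{13}$ are values on extendable types with three pieces, so they vanish. Hence
$$\nu[\alpha_0^2,\ \beta_3+\beta_4,\ \beta_5]=\nu[\alpha_0^2,\ \beta_3,\ \beta_4+\beta_5].$$
Taking $\beta_3=(1,0)$ shows that all types $[\alpha_0^2\beta\gamma]$ have the same value.

The divisor $\Delta_*$ has value $1$ on these types. It has value $0$ on all types with at most two pieces, by (5). Subtracting a multiple of $\Delta_*$ therefore makes $\nu$ vanish on all types with three pieces. Types with four pieces are extendable, so $\nu$ now vanishes on every $(4,0)$-type.

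**Step 2: genus 1.** By (3), $\Delta+TR$ has value $3-4+1=0$ on every $(4,0)$-type, and value $12-4=8$ on every $(4,1)$-type. Use it to make $\nu$ vanish on the one-piece $(4,1)$-type, if there is one.

Call $[\alpha^3\beta]$ *exceptional* if $\beta=(1,0)$ and $\delta(\alpha)=1$. If this type exists, then $g=\binom{d-2}2$ and $\beta_0=(1,0)$. There are then no types $[\alpha_0^2\beta\gamma]$, so the argument of Step 1 shows that $\Delta_*$ vanishes on all $(4,0)$-types. It has value $0$ on the one-piece type and $-1$ on the exceptional type. Use it to make $\nu$ vanish on the exceptional type too.

We claim that every other $(4,1)$-type has the same value as a type with fewer pieces. There are three cases.

1. *The type is extendable.* Add a leg, and use (R1) to fuse two legs on different pieces instead.

2. *The type contains $\alpha^2$ with $p(\alpha)\ge3$, or $\alpha^3$ with $p(\alpha)\ge4$ and $\delta(\alpha)\ge2$.* Replacing this $\alpha^k$ by $(\alpha-(0,1))^{k+1}$ gives a $(5,2)$-type. In (R2), choosing three legs on the new piece recovers the original type. Choosing legs on different pieces gives a type with fewer pieces.

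3. *Neither case applies.* Pieces with one leg have $p=0$. Pieces with two legs have $p=1$, because $p=2$ forces $\delta\ge1$ and hence extendability. Since $\sum p=g-1\ge3$, the type is $[\alpha^3\beta]$ with $p(\alpha)\ge3$ and $\delta(\alpha)\in\{1,2\}$.

   The pair $(p,\delta)=(3,2)$ is impossible, since $5$ is not a triangular number. As case 2 does not apply, $\delta(\alpha)=1$. The type is not exceptional, so we can write $\beta=\beta'+\beta''$. Applying (R1) to $[\alpha^3\beta'\beta'']$ shows that our type has the same value as $[(\alpha+\beta')^3\beta'']$. The latter is extendable by (4), so case 1 applies to it.

Induction on the number of pieces completes the proof. ∎

## 7. Proof of the Theorem

If $\delta=0$, then $W=\mathbb P^N$ and $V$ is the complement of a hypersurface, so the theorem is clear. Assume $\delta>0$, so that $d\ge3$.

**Proof of (a).** We first show that $\operatorname{Cl}(\mathcal X)_{\mathbb Q}$ is spanned by $C$, $TR$ and the components of $\Delta$.

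Suppose $g\le3$. Then $d\ge2g-1$. Ordering the points at infinity gives a finite étale cover of $\mathcal X\setminus\Delta$. This cover is open in the vector bundle over $\mathcal M_{g,d}$ with fibre $H^0(\mathcal O(\sum p_i))^{\oplus2}$. By Harer's theorem (see [AC]), its rational Picard group is generated by $C$ and the $\psi_i$. The determinant of the principal parts at $p_i$ and $p_j$ vanishes nowhere, so $\psi_i+\psi_j=0$ for $i\ne j$. Since $d\ge3$, all $\psi_i$ vanish.

Suppose $g\ge4$, and let $\xi$ be a $\mathbb Q$-divisor on $\mathcal X$. Modify it as in Proposition 11. By Lemma 8, on $\mathcal X^\circ$ we have $\mathcal H^1(I_{\mathcal X})=0$, and $\xi$ has zero germ in $\mathcal H^2(I_{\mathcal X})$ at every point. So its class comes from $H^2(\mathcal X^\circ)$.

By Proposition 6, the class of $\xi$ vanishes in $H^2((X_a)_{\rm sm})$ for general $a$. The same proposition gives $H^1((X_a)_{\rm sm})=IH^1(X_a)=0$. On a smooth variety with $H^1=0$, the first Chern class is injective on $\operatorname{Pic}\otimes\mathbb Q$. Hence $\xi|_{X_a}$ is torsion.

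Taking $a$ very general, we see that $\xi$ is torsion on the geometric generic fibre. By taking norms, it is torsion on the generic fibre. So a multiple of $\xi$ is linearly equivalent to a combination of prime divisors that do not dominate $\mathcal B$. By Corollary 3(iii), each such divisor is the full preimage of a hypersurface in $\mathcal B$. It is torsion because $\operatorname{Pic}(\mathcal B)$ is finite. This proves the assertion about $\mathcal X$.

Every divisor in $W\setminus V$ is $PGL_3$-invariant with reduced general curve, so it meets $\mathcal X$. Thus the divisorial part of $W\setminus\mathcal X$ is $TL\cup NL$.

The universal normalized curve over $V$ is irreducible. So is the cover $\mathcal N\to V$ that marks a node, because monodromy is transitive on the nodes [H]. These two varieties map equivariantly to the dual plane and to the plane respectively, where the stabilizers are connected. It follows that $TL$ and $NL$ are irreducible. Now (1) and the formula for $TR$ give (a).

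**Proof of (b).** We work in $\operatorname{Pic}(V)_{\mathbb Q}$, where $A$ is the hyperplane class of $\mathbb P^N$. On $\mathcal N$, let $H$ be the pullback of the class of a line under the position of the node. Its norm is $NL$.

The Hessian determinant at the node trivializes $2A+2(d-3)H$. The leading term of the discriminant along $V$ trivializes $3(d-1)^2A-\operatorname{Nm}(A+dH)$. Therefore
$$\delta A+(d-3)NL=0,\qquad (3(d-1)^2-\delta)A-d\,NL=0.$$
The determinant of this system is $-3(\delta+(d-3)(d-1)^2)\ne0$. So $A=NL=0$, and (1) gives $B=C=0$. By (a), $\operatorname{Pic}(V)$ is torsion.

For a smooth compactification $\bar V$, the group $\operatorname{Pic}(V)$ is the quotient of $\operatorname{Pic}(\bar V)$ by a finitely generated subgroup. Hence $\operatorname{Pic}^0(\bar V)=0$. So $\operatorname{Pic}(V)$ is finitely generated, and therefore finite.

**Proof of (c).** The statement for $1$-forms follows from $\operatorname{Pic}^0(\bar V)=0$. For $2$-forms and $g\le3$, use the vector bundle in the proof of (a) and the vanishing $H^{2,0}(\overline{\mathcal M}_{g,d})=0$ [AC].

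For $g\ge4$, a holomorphic $2$-form defines a class in $IH^2(\mathcal X)\otimes\mathbb C$. By Propositions 11 and 6, this class vanishes on $V\cap X_a$ for general $a$. So the form itself restricts to zero on a general fibre. Smooth projective models of these fibres have no holomorphic $1$-forms, since $IH^1(X_a)=0$. The form is therefore pulled back from $\mathbb P^d$, and it vanishes. ∎
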